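\documentclass[12pt]{amsart}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage[T1]{fontenc}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title[Closing orbits without hyperbolicity]{On invariant measures of rational maps: closing orbits without hyperbolicity}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $f$ be an arbitrary rational map of degree at least two and $J$ its Julia set. We prove that any finite list of long orbit segments in $J$ is followed, in the mean, by a single repelling cycle. Thus $f:J\to J$ has the almost specification property. It follows that every invariant measure on $J$, including every measure with zero Lyapunov exponent, is a limit of repelling cycles and is approximated, with its entropy, by hyperbolic sets. We deduce that the pressure of every continuous potential can be computed from the preimages of any point of $J$, and that the level-2 large deviation principle holds for the measure of maximal entropy of every rational map.
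\end{abstract}

\maketitle

\section{Introduction}

Let $f:\hat\C\to\hat\C$ be a rational map of degree $d\ge 2$, let $J$ be its Julia set, and let $\M$ be the set of $f$-invariant probability measures on $J$ with the weak-* topology. Distances and derivatives are spherical. We write $h(\mu)$ for the entropy of $\mu\in\M$ and $\chi(\mu)=\int\log|f'|\,d\mu$ for its Lyapunov exponent. By a theorem of Przytycki \cite{Pr93}, $\chi(\mu)\ge 0$. We ask how much of $\M$ can be seen from the repelling cycles and the hyperbolic sets of $f$. A {\it hyperbolic set} is a compact set $X$ with $f(X)\subset X$ on which $|(f^k)'|>1$ for some $k$.

For an ergodic measure with positive exponent the answer is classical. Disks of definite size can be pulled back univalently along typical backward orbits, and Katok's construction \cite{Ka} then approximates the measure, with its entropy and exponent, by hyperbolic sets; see \cite[Theorem 11.6.1]{PU}.

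This method is not available when the exponent vanishes. The work of Levin and Przytycki, which is our starting point, shows that this case cannot be ignored. They study an infinitely renormalizable quadratic polynomial and the intersection $J_\infty$ of the orbits of its small Julia sets. This set contains no periodic point and no hyperbolic set \cite{LPI}. If infinitely many renormalizations are satellite, then all invariant measures on $J_\infty$ have zero exponent \cite{LP}, and the Julia set need not be locally connected. Further measures that are not covered by Katok's construction come from indifferent cycles (see \cite{AC}, \cite{PM} for the dynamics around them) and from minimal postcritical sets, which can carry arbitrarily many ergodic measures \cite{CoR}.

The usual way to approximate all invariant measures at once is Bowen's specification property \cite{Bow}, \cite{Si}. Blokh \cite{Bl} proved it for every mixing map of an interval. A rational map has it when $f:J\to J$ is a factor of a full shift, for example when $f$ is a polynomial with a connected and locally connected Julia set. We show that a version in which orbits are followed in the mean holds for every rational map.

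For $x,y\in\hat\C$ put
$$\bar d_n(x,y)=\frac1n\sum_{k=0}^{n-1}\dist(f^k(x),f^k(y)),\qquad \delta_{x,n}=\frac1n\sum_{k=0}^{n-1}\delta_{f^k(x)}.$$

\begin{theorem}\label{thm:main}
For every rational map $f$ of degree at least $2$ there are an integer $n_0$ and a sequence $\eta_n\to0$ with the following property. Let $x_1,\dots,x_m\in J$ and $n_1,\dots,n_m\ge n_0$, and put $s_0=0$, $s_i=n_1+\dots+n_i$. Then there is a repelling periodic point $y$ such that $f^{s_m}(y)=y$ and
$$\bar d_{n_i}\big(f^{s_{i-1}}(y),x_i\big)\le\eta_{n_i},\qquad i=1,\dots,m.$$
\end{theorem}

\begin{remark}
During a segment of length $n$ the two orbits are more than $\eps$ apart at most $n\eta_n/\eps$ times. So $f:J\to J$ has the {\it almost specification property}, introduced by Pfister and Sullivan \cite{PS07} as the $g$-almost product property; see also \cite{Th}. Their results therefore apply to every rational map. For instance, every $\mu\in\M$, ergodic or not, has generic points, and these form a set of topological entropy $h(\mu)$.
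\end{remark}

We measure the distance between probability measures on $\hat\C$ by
$$\kappa(\mu,\nu)=\sup\Big\{\int g\,d\mu-\int g\,d\nu:\ g \mbox{ is $1$-Lipschitz}\Big\}.$$
This metric is convex, induces the weak-* topology, and satisfies $\kappa(\delta_{x,n},\delta_{y,n})\le\bar d_n(x,y)$.

\begin{coro}\label{coro:hyp}
Let $\eps>0$ and $\mu\in\M$.
\begin{enumerate}
\item[(i)] There is a transitive hyperbolic set $X\subset J$ such that for every $x\in J$ some $y\in X$ satisfies $\limsup_n\bar d_n(x,y)\le\eps$.
\item[(ii)] For all large $n$, the map $f^n$ has at least $e^{n(h(\mu)-\eps)}$ repelling fixed points $y$ with $\kappa(\delta_{y,n},\mu)\le\eps$.
\item[(iii)] There is a transitive hyperbolic set in $J$ with topological entropy at least $h(\mu)-\eps$, all of whose invariant measures are within $\eps$ of $\mu$. If $\chi(\mu)=0$, one can also require that they all have exponent at most $\eps$.
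\end{enumerate}
\end{coro}

In particular, {\it the measures equidistributed on repelling cycles are dense in $\M$}. Hence $\M$ is the Poulsen simplex, and by \cite{LOS} it is the same for all rational maps up to an affine homeomorphism. As far as we know, the density of periodic measures was open even for quadratic polynomials. For the polynomials of \cite{LP}, part (iii) says that every invariant measure on $J_\infty$ is a limit of hyperbolic sets with exponents tending to zero. For a Cremer point of any rational map, part (ii) gives repelling cycles that spend almost all of their time near that point.

For a continuous $\phi:J\to\R$ let $S_n\phi=\sum_{k<n}\phi\circ f^k$, and let $P(\phi)=\sup_{\mu\in\M}(h(\mu)+\int\phi\,d\mu)$ be the topological pressure. In the next two statements preimages are counted with multiplicity.

\begin{coro}\label{coro:press}
For every continuous $\phi:J\to\R$,
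$$\frac1n\log\sum_{f^n(y)=w}e^{S_n\phi(y)}\to P(\phi)\quad\mbox{uniformly in } w\in J.$$
Moreover, $P(\phi)$ is the supremum of the pressures of $\phi$ on the hyperbolic subsets of $J$.
\end{coro}

Define a function on the probability measures on $J$ by $I(\mu)=\log d-h(\mu)$ for $\mu\in\M$ and $I(\mu)=+\infty$ otherwise.

\begin{coro}\label{coro:ldp}
Let $\Sigma_n$ be the distribution of $\delta_{y,n}$, where $y$ is chosen either according to the measure of maximal entropy, or uniformly among the $d^n$ preimages of an arbitrary point $w_n\in J$. Then, for every open set $\mathcal U$ and every closed set $\mathcal F$ of probability measures on $J$,
$$\liminf_{n\to\infty}\frac1n\log\Sigma_n(\mathcal U)\ge-\inf_{\mathcal U}I,\qquad
\limsup_{n\to\infty}\frac1n\log\Sigma_n(\mathcal F)\le-\inf_{\mathcal F}I.$$
\end{coro}

The limit in Corollary \ref{coro:press} was known for H\"older potentials with $\sup\phi<P(\phi)$, see \cite{DU}, \cite{Pr90}. Upper bounds as in Corollary \ref{coro:ldp} go back to Pollicott and Sharp \cite{PoS}. The full principle was proved by Comman and Rivera-Letelier \cite{CR} for topological Collet--Eckmann maps, which have no measure of zero exponent on $J$. For interval maps and Lebesgue measure, a large deviation principle without hyperbolicity is due to Chung, Rivera-Letelier and Takahasi \cite{CRT}.

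\begin{remark}
Our results do not decide which measures have zero exponent. In particular, they do not address the conjecture of \cite{LP} that the satellite assumption there is unnecessary. The proof gives no rate for $\eta_n$, and it does not give Bowen's specification.
\end{remark}

Here is the idea of the proof. Fix an orbit segment of length $n$ in $J$. Let $u(w)$ be the least mean distance between this segment and a backward orbit of the point $w$. Since the iterates are not normal on $J$, there are arbitrarily large $n$ for which $u$ is small on a continuum of definite size. This continuum might lie in a set like $J_\infty$, where there is no expansion to work with. The main point, proved in Sect.~\ref{sec:cost}, is that the Dirichlet integral of $u$ tends to zero, after a modification of $u$ in the rotation domains. Otherwise we find an invariant Sobolev function whose level sets produce infinitely many independent invariant line fields on $J$, and this contradicts a theorem of Sullivan. So $u$ is almost constant off a set of small capacity. It is therefore small on a large part of a fixed hyperbolic Cantor set, and from a point of that set the orbit can be closed.

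Several ingredients are borrowed. Taking the extremum over preimages is a standard device of ergodic optimization \cite{Bo}. Sobolev spaces were used to study transfer operators in complex dynamics by Dinh and Sibony \cite{DS}. Closing an orbit through a small disk that avoids the critical values follows Przytycki's use of safe points \cite{Pr99}. The obstruction that we have to exclude is an invariant subset of $J$ of positive area with a special structure. Related sets, on which $f$ is injective, were recently studied by Lim \cite{Lim} by a different method.

Theorem \ref{thm:main} is proved in Sections \ref{sec:prel}--\ref{sec:proof} and the corollaries in Sect.~\ref{sec:coro}.

\section{Preliminaries}\label{sec:prel}

We fix notation and recall standard facts. For the basic theory of rational maps see \cite{Mi}. The sphere has radius $1$, $A$ is its area measure, and $B(z,r)$ is the open disk of radius $r$ about $z$. Unless another measure is named, ``almost everywhere'' refers to $A$.

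\medskip

{\bf (A)}. Let $R$ be the union of the rotation domains of $f$, that is, of its periodic Siegel disks and Herman rings. There are finitely many of them, and $f$ maps $R$ bijectively onto itself. So $\hat\C\setminus R$ contains $J$, is backward invariant and has non-empty interior. By Sullivan's theorem \cite{Su} and the classification of periodic components, a recurrent point of the Fatou set either lies in $R$ or is an attracting periodic point.

Each complementary component of a rotation domain is a non-degenerate continuum. Fix $\eps_0\in(0,1)$ such that $J$ and all these continua have diameter greater than $2\eps_0$. Then
\begin{equation}\label{eq:circle}
\mbox{no circle of radius at most $\eps_0$ centered in $J$ is contained in $R$.}
\end{equation}
Recall that if an open set $U$ meets $J$, then $f^n(U)\supset J$ for all large $n$. We also need the following finiteness theorem.

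\begin{theorem}[\cite{Su}, \cite{MS}]\label{thm:sul}
The bounded measurable Beltrami differentials $\nu$ that vanish off $J$ and satisfy $f^*\nu=\nu$ almost everywhere form a vector space of finite dimension.
\end{theorem}

{\bf (B)}. Let $H^1$ be the Sobolev space of real functions on $\hat\C$ with square integrable gradient, see \cite{EG}. For $u,v\in H^1$ put
$$D(u,v)=\int\nabla u\cdot\nabla v\,dA,\qquad D(u)=D(u,u),\qquad e_u=|\nabla u|^2A,$$
and let $\bar u$ be the mean value of $u$. We use the following facts.

(B1) If $u,v\in H^1$, then $\min(u,v)\in H^1$, and $\nabla u=\nabla v$ almost everywhere on $\{u=v\}$.

(B2) The measure $e_u$ is conformally invariant, and finite sets are removable for bounded functions with finite Dirichlet integral. In particular, if $u\in H^1$ is bounded, then $u\circ f\in H^1$ and $D(u\circ f)=d\cdot D(u)$.

(B3) Let $u\in H^1$ be continuous and let $S_r$ be the circle of radius $r$ about a given point. For almost every $r$ we have $(\osc_{S_r}u)^2\le2\pi r\int_{S_r}|\nabla u|^2$. Hence
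\begin{equation}\label{eq:osc}
\int_0^1(\osc_{S_r}u)^2\,\frac{dr}{r}\le2\pi D(u).
\end{equation}
Together with the Poincar\'e inequality this gives, for $0<r_1<1$,
\begin{equation}\label{eq:max}
\int_{r_1}^1\max_{S_r}|u-\bar u|^2\,\frac{dr}{r}\le C(r_1)D(u),
\end{equation}
where $C(r_1)$ does not depend on the center.

(B4) Let $\sigma$ be a probability measure with $\sigma(B(z,r))\le Cr^\alpha$ for all $z,r$ and some $\alpha>0$. Its logarithmic potential is bounded, so $\sigma-A/4\pi$ is the Laplacian of a function in $H^1$. Therefore, for continuous $u\in H^1$,
\begin{equation}\label{eq:frost}
\Big|\int u\,d\sigma-\bar u\Big|\le C_\sigma\sqrt{D(u)}.
\end{equation}

{\bf (C)}. Let $H^1_0(R)$ be the closure of $C^\infty_c(R)$ in $H^1$. For $u\in H^1$ let $\Pi u$ be the function with the least Dirichlet integral in $u+H^1_0(R)$. If $R$ is empty, $\Pi$ is the identity. By the Dirichlet principle, $\Pi$ is a bounded linear operator on $H^1$, the function $\Pi u$ is harmonic in $R$, the bounds $a\le u\le b$ imply $a\le\Pi u\le b$, and
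\begin{equation}\label{eq:Pi}
D(\Pi u)\le D(u),\quad\mbox{with equality only if } \Pi u=u.
\end{equation}
By (A), the set $R$ is regular for the Dirichlet problem. So if $u$ is continuous, then $\Pi u$ is continuous and equals $u$ on $\hat\C\setminus R$.

For a Herman ring, let $\omega$ be the continuous function on $\hat\C$ that is harmonic in the ring and equals $0$ and $1$ on the two components of its complement. It is the limit in $H^1$ of its truncations, which are locally constant near the complement. So $\omega\in H^1$, and $\nabla\omega=0$ almost everywhere off the ring.

\medskip

{\bf (D)}. For a bounded function $u$ put
$$(Mu)(w)=\min_{f(z)=w}u(z).$$
The operator $M$ is monotone, commutes with adding constants and preserves continuity. Since $f$ maps null sets to null sets, $M$ also acts on functions that are defined almost everywhere.

\begin{lemma}\label{lem:M}
Let $u\in H^1$ be bounded. Then $Mu\in H^1$, $(Mu)\circ f\le u$ and $e_{Mu}\le f_*e_u$. In particular $D(Mu)\le D(u)$, and if equality holds, then $e_{Mu}=f_*e_u$.
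\end{lemma}

\begin{proof}
The inequality $(Mu)\circ f\le u$ is clear. On a disk without critical values we have $Mu=\min_i u\circ g_i$, where $g_1,\dots,g_d$ are the branches of $f^{-1}$. By (B1), almost everywhere on this disk,
$$|\nabla Mu|^2\le\sum_{i=1}^d|\nabla(u\circ g_i)|^2.$$
By conformal invariance, the right-hand side is the density of $f_*e_u$. The critical values are removable by (B2).
\end{proof}

Let
$$\K=\{u\in H^1:\ 0\le u\le\pi,\ D(u)\le4\pi\},\qquad T=\Pi\circ M.$$
By Rellich's theorem, $\K$ is a compact metric space for the $L^2$ distance, and its topology coincides with the weak topology of $H^1$. By (C) and Lemma \ref{lem:M}, $T(\K)\subset\K$. The map $M$ is continuous on $\K$ because it preserves bounded convergence almost everywhere, and $\Pi$ is weakly continuous. So {\bf $T:\K\to\K$ is a continuous map of a compact metric space}.

\medskip

{\bf (E)}. Fix a cycle $O$ of period at least $3$. Fix a repelling periodic point $q\notin O$, of period $p$, which is not on the forward orbit of any critical point. Let $g$ be the branch of $f^{-p}$ that fixes $q$. Choose a small disk $B=B(q,r_0)$ disjoint from $O$ such that $g(B)\subset B$ and $g^j\to q$ uniformly on $B$. Write $tB=B(q,tr_0)$, and fix $\ell$ such that $f^\ell(\frac14B)\supset J$.

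{\bf A return of order $n$ is a holomorphic map $H:B\to\frac12B$ such that $f^n\circ H=\mathrm{id}$.}

All returns contract the hyperbolic metric of $B$ by a common factor $\theta<1$. So a return of order $n$ has a unique fixed point, which is a repelling fixed point of $f^n$. A composition of returns is a return, and the orders add. Different returns of the same order have disjoint images.

Suppose that $y\in\frac14B$ and $f^k(y)=q$. Then $y$ is not a critical point of $f^k$. Composing the local inverse that sends $q$ to $y$ with $g^j$, we obtain a return of order $k+pj$ for every large $j$. Taking $k=\ell$ and $k=\ell+1$, we get returns of two consecutive orders. Hence {\it there is $n_0$ such that returns of every order $n\ge n_0$ exist}.

Next take $k$ divisible by $p$ and so large that, besides $y=q$, there is another solution $y\in\frac14B$ of $f^k(y)=q$. We get two different returns $h_0,h_1$ of the same order $s$. Let $\Lambda\subset J$ be the Cantor set that they generate, and let $\sigma$ be the $(\frac12,\frac12)$ Bernoulli measure on it. For every $k$, the sets $h_{i_1}\circ\dots\circ h_{i_k}(B)$ cover $\Lambda$ and have diameter $O(\theta^k)$. If the codes of two points of $\Lambda$ first differ at place $k+1$, then $f^{sk}$ sends these points to the disjoint compact sets $h_0(\Lambda)$ and $h_1(\Lambda)$. As $f$ is Lipschitz, their distance is at least $C^{-k-1}$ for a constant $C$. It follows that, for some $\alpha>0$ and all $z,r$,
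\begin{equation}\label{eq:sigma}
\sigma(B(z,r))\le C'r^\alpha.
\end{equation}

\section{The cost of following an orbit}\label{sec:cost}

The following rigidity statement is the heart of the paper.

\begin{theorem}\label{thm:rigid}
Every $T$-invariant Borel probability measure $\PP$ on $\K$ is supported on the constant functions.
\end{theorem}

\begin{proof}
{\it Step 1: an invariant measure for $f$.} For $V\in\K$ we have $D(TV)\le D(MV)\le D(V)$. Since $D$ is a bounded Borel function on $\K$ and $\PP$ is invariant, both inequalities are equalities for $\PP$-almost every $V$. By (\ref{eq:Pi}) and Lemma \ref{lem:M}, such $V$ satisfy
\begin{equation}\label{eq:noloss}
TV=MV,\qquad (TV)\circ f\le V,\qquad e_{TV}=f_*e_V.
\end{equation}
Also, $\PP$-almost every $V$ belongs to $T(\K)$ and so is harmonic in $R$.

Put
$$W=\int V\,d\PP(V),\qquad\rho=\int|\nabla V|^2\,d\PP(V).$$
The first integral is taken in $H^1$; note that the weak and the norm topology of $H^1$ have the same Borel sets. Then $W\in\K$, $W$ is harmonic in $R$, and $|\nabla W|^2\le\rho$. Integrating (\ref{eq:noloss}) and using the invariance of $\PP$, we find that
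$$W\circ f\le W\quad\mbox{almost everywhere},$$
and that $e=\rho A$ is a finite $f$-invariant measure.

Since $\int(W-W\circ f)\,de=0$, we have $W\circ f=W$ almost everywhere on $\{\rho>0\}$. Up to a null set, this set contains
$$S=\{\nabla W\ne0\}.$$
By (B1) and (B2),
\begin{equation}\label{eq:inv}
W\circ f=W\quad\mbox{and}\quad\nabla(W\circ f)=\nabla W\qquad\mbox{almost everywhere on } S.
\end{equation}
In particular, $f$ maps almost every point of $S$ into $S$.

\smallskip

{\it Step 2: $S\cap J$ has zero area.} On $S$ consider the Beltrami differential $\nu=\bar\partial W/\partial W$. It has modulus $1$ because $W$ is real, and $f^*\nu=\nu$ on $S$ by (\ref{eq:inv}). Let $\hat S=\bigcup_{k\ge0}f^{-k}(S)$. On $f^{-k}(S)$ put $\hat\nu=(f^k)^*\nu$ and $\hat W=W\circ f^k$. By (\ref{eq:inv}) these definitions agree for different $k$. Up to null sets, $\hat S$ is completely invariant, $f^*\hat\nu=\hat\nu$ and $\hat W\circ f=\hat W$. Hence, for every Borel set $E\subset\R$, the restriction of $\hat\nu$ to $J\cap\hat S\cap\hat W^{-1}(E)$, extended by zero, is an invariant Beltrami differential.

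By (B1), each level set of $W$ meets $S$ in a null set. So if $A(S\cap J)>0$, then the distribution of $W$ on $S\cap J$ is a non-zero measure without atoms, and infinitely many pairwise disjoint sets $E$ have positive mass. The corresponding differentials are linearly independent. This contradicts Theorem \ref{thm:sul}.

\smallskip

{\it Step 3: $W$ is constant.} By the Poincar\'e recurrence theorem, $e$-almost every point is recurrent. So by (A) and Step 2, $\nabla W=0$ almost everywhere off $R$.

In $R$ the function $W$ is harmonic and does not increase along orbits, and every point is recurrent. So $W$ is constant along orbits in $R$, and therefore on the invariant circles. Thus $W$ is constant on each Siegel disk. On each Herman ring $R_i$ it has the form $a_i+b_i\omega_i$, with $\omega_i$ as in (C). The function $W-\sum_ib_i\omega_i$ then has zero gradient almost everywhere on $\hat\C$, so it is constant.

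We may therefore take $W$ to be continuous, and then $W\circ f\le W$ everywhere. As $W$ is harmonic on the Fatou set, it attains its maximum at a point $z_0\in J$. It then attains its maximum at all iterated preimages of $z_0$, which are dense in $J$. So $W$ is constant on $J$. Hence all $b_i$ vanish and $W$ is constant.

\smallskip

{\it Step 4.} We now have
$$\int\big(V-(TV)\circ f\big)\,d\PP(V)=W-W\circ f=0,$$
and the integrand is non-negative by (\ref{eq:noloss}). So $V=(TV)\circ f$ for $\PP$-almost every $V$. By (B2) and Step 1, $D(V)=d\cdot D(TV)=d\cdot D(V)$. Since $d\ge2$, this gives $D(V)=0$.
\end{proof}

For $x\in J$ and $n\ge1$ define the {\it cost function}
$$u_{x,n}(w)=\min_{f^n(y)=w}\bar d_n(x,y),\qquad w\in\hat\C.$$

\begin{prop}\label{prop:cost}
The function $u_{x,n}$ is continuous and belongs to $\K$. There are continuous functions $v_{x,n}\in\K$ such that $v_{x,n}=u_{x,n}$ on $\hat\C\setminus R$ and
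$$\lim_{n\to\infty}\ \sup_{x\in J}D(v_{x,n})=0.$$
\end{prop}

\begin{proof}
For $z\in\hat\C$ let $\psi_z=\dist(\cdot,z)$. Then $0\le\psi_z\le\pi$ and $D(\psi_z)=4\pi$. Given $x$ and $n$, put $x_k=f^k(x)$, $u^0=v^0=0$, and for $0\le k<n$,
$$u^{k+1}=M\Big(u^k+\frac1n\psi_{x_k}\Big),\qquad v^{k+1}=\Pi M\Big(v^k+\frac1n\psi_{x_k}\Big).$$
Then $u^n=u_{x,n}$, and we set $v_{x,n}=v^n$. By induction, using (C), Lemma \ref{lem:M} and the triangle inequality for $\sqrt D$, the functions $u^k$ and $v^k$ are continuous, take values in $[0,\pi k/n]$ and have Dirichlet integral at most $4\pi k^2/n^2$. So they belong to $\K$. They agree on $\hat\C\setminus R$ because this set is backward invariant. Furthermore,
\begin{equation}\label{eq:pseudo}
0\le v^{k+1}-Tv^k\le\pi/n.
\end{equation}

For $v\in\K$ let $\Gamma(v)=\sup_z|D(v,\psi_z)|$. The map $z\mapsto\psi_z$ is continuous in the norm of $H^1$, by dominated convergence, so its image is compact. Hence $\Gamma$ is continuous on $\K$. It vanishes on the constants. By (\ref{eq:Pi}) and Lemma \ref{lem:M},
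$$D(v^{k+1})\le D\Big(v^k+\frac1n\psi_{x_k}\Big)\le D(v^k)+\frac2n\Gamma(v^k)+\frac{4\pi}{n^2}.$$
Let $\PP_{x,n}$ be the probability measure on $\K$ that is equidistributed on $v^0,\dots,v^{n-1}$. Summing over $k$ we get
\begin{equation}\label{eq:sum}
D(v_{x,n})\le2\int\Gamma\,d\PP_{x,n}+\frac{4\pi}{n}.
\end{equation}

Take any sequences $n_i\to\infty$ and $x^{(i)}\in J$. By (\ref{eq:pseudo}) and the continuity of $T$, every weak-* limit point of the measures $\PP_{x^{(i)},n_i}$ is $T$-invariant. By Theorem \ref{thm:rigid} it is supported on the constants. So the right-hand side of (\ref{eq:sum}) tends to zero along these sequences.
\end{proof}

\section{Lemmas}\label{sec:lemmas}

We first show that, at suitable times, the cost is small on average over the Cantor set $\Lambda$.

\begin{lemma}\label{lem:small}
Let $x\in J$ and $0<\eps<\eps_0$. There are arbitrarily large $n$ such that $\int u_{x,n}\,d\sigma\le4\eps$.
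\end{lemma}

\begin{proof}
Let $U$ be a small closed disk centered at $x$, and let $n$ be the first time at which $f^n(U)\not\subset B(f^n(x),\eps)$. This time exists because $f^k(U)\supset J$ for large $k$ and $\diam J>2\eps$. It tends to infinity as $U$ shrinks to $x$. Write $u=u_{x,n}$ and $v=v_{x,n}$, and let $S_r$ be the circle of radius $r$ about $f^n(x)$.

By the choice of $n$, we have $u\le\eps$ on $f^n(U)$. This set is connected, contains $f^n(x)$ and is not contained in $B(f^n(x),\eps)$. So it meets $S_r$ for every $r\le\eps$.

Put $r_1=\eps\exp(-16\pi^2/\eps^2)$ and give $[r_1,\eps]$ the measure $dr/r$, of total mass $16\pi^2/\eps^2$. Since $D(u)\le4\pi$, inequality (\ref{eq:osc}) shows that the radii with $\osc_{S_r}u>\eps$ make up at most half of this mass. By (\ref{eq:max}) and Proposition \ref{prop:cost}, if $n$ is large, the radii with $\max_{S_r}|v-\bar v|>\eps$ make up less than half. So there is $r\in[r_1,\eps]$ such that
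$$u\le2\eps\quad\mbox{and}\quad|v-\bar v|\le\eps\qquad\mbox{on } S_r.$$
By (\ref{eq:circle}), the circle $S_r$ contains a point outside $R$, and at this point $u=v$. Hence $\bar v\le3\eps$.

Finally, $u=v$ on $\Lambda$. By (\ref{eq:sigma}), (\ref{eq:frost}) and Proposition \ref{prop:cost},
$$\int u\,d\sigma\le\bar v+C_\sigma\sqrt{D(v)}\le4\eps$$
when $n$ is large.
\end{proof}

Next we turn a backward orbit of small cost into a return.

\begin{lemma}\label{lem:close}
Let $x\in J$ and $0<\eps<\eps_0$. There is a return $H$, of some order $N$, such that
$$\sup_{z\in B}\bar d_N(H(z),x)\le6\eps.$$
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:small} to $x'=f^\ell(x)$, and let $n$ be one of the large times that it provides. The constants implied by $O(\cdot)$ below do not depend on $n$.

Put $r=n^{-2/\alpha}$. The map $f^{n+\ell}$ has at most $(2d-2)(n+\ell)$ critical values. By (\ref{eq:sigma}), their $r$-neighborhood has $\sigma$-measure $O(1/n)$. Since $u_{x',n}\ge0$, for large $n$ there is a point $w\in\Lambda$ outside this neighborhood with $u_{x',n}(w)\le5\eps$. Choose $y$ such that
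$$f^n(y)=w,\qquad\bar d_n(x',y)\le5\eps.$$
As $y\in J$, there is $y'\in\frac14B$ with $f^\ell(y')=y$. Let $G$ be the branch of $f^{-(n+\ell)}$ on $B(w,r)$ with $G(w)=y'$.

For large $n$ the disk $B(w,r)$ lies in $B$, so it is disjoint from the cycle $O$. Hence the maps $f^j\circ G$, $0\le j\le n+\ell$, take values in the hyperbolic surface $\hat\C\setminus O$. The hyperbolic metric of this surface is bounded below by a multiple of the spherical one. By the Schwarz lemma,
\begin{equation}\label{eq:diam}
\diam f^j\circ G\big(B(w,r/n)\big)=O(1/n),\qquad0\le j\le n+\ell.
\end{equation}

By (E), there is a composition $\tilde h=h_{i_1}\circ\dots\circ h_{i_k}$ with $k=O(\log n)$ such that $w\in\tilde h(B)\subset B(w,r/n)$. Put
$$H=G\circ\tilde h,\qquad N=\ell+n+sk.$$
Then $f^N\circ H=\mathrm{id}$. By (\ref{eq:diam}) with $j=0$, we have $H(B)\subset\frac12B$ for large $n$. So $H$ is a return of order $N$.

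Let $z\in B$. For $\ell\le j<\ell+n$ the point $f^j(H(z))$ is within $O(1/n)$ of $f^{j-\ell}(y)$, by (\ref{eq:diam}), while $f^j(x)=f^{j-\ell}(x')$. Each of the other $\ell+sk$ times contributes a distance at most $\pi$. Thus
$$N\,\bar d_N(H(z),x)\le5\eps n+O(1)+\pi(\ell+sk)=5\eps n+O(\log n).$$
For large $n$ this is at most $6\eps N$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

Let $n_0$ be as in (E). We prove the following stronger statement, which is also used for the corollaries.

\begin{prop}\label{prop:return}
There is a sequence $\eta_n\to0$ such that, for every $x\in J$ and $n\ge n_0$, some return $H$ of order $n$ satisfies
$$\bar d_n(H(z),x)\le\eta_n\quad\mbox{for all } z\in B.$$
\end{prop}

\begin{proof}
For $n\ge n_0$ the set of returns of order $n$ is finite and non-empty. Put
$$\eta_n=\sup_{x\in J}\ \min_H\ \sup_{z\in B}\bar d_n(H(z),x),$$
where the minimum is over this set. We must show that $\eta_n\to0$.

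Fix $\eps\in(0,\eps_0)$. Say that a return $H$ of order $N$ {\it serves} $x$ if $\sup_{z\in B}\bar d_N(H(z),x)<7\eps$. For a given $H$ this is an open condition on $x$. By Lemma \ref{lem:close} and the compactness of $J$, there is a finite family of returns such that each point of $J$ is served by one of them. Let $N_*$ be the largest of their orders.

Let $x\in J$ and $n\ge n_0+N_*$. Choose a return $H_1$ from the family that serves $x$, and let $N_1$ be its order. Then choose $H_2$, of order $N_2$, that serves $f^{N_1}(x)$, and so on. Stop as soon as the remaining time $n-N_1-\dots-N_k$ is less than $n_0+N_*$. It is then at least $n_0$, so there is a return $H_{k+1}$ of exactly this order.

The composition $H=H_1\circ\dots\circ H_{k+1}$ is a return of order $n$. For $z\in B$ and each $i$, the point $f^{N_1+\dots+N_{i-1}}(H(z))$ lies in $H_i(B)$. Therefore
$$\bar d_n(H(z),x)\le7\eps+\pi(n_0+N_*)/n.$$
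So $\limsup\eta_n\le7\eps$, and $\eps$ is arbitrary.
\end{proof}

Now let $x_i$ and $n_i$ be as in Theorem \ref{thm:main}, and let $H_i$ be the return given by Proposition \ref{prop:return} for $x_i$ and $n_i$. The fixed point $y$ of $H_1\circ\dots\circ H_m$ is a repelling fixed point of $f^{s_m}$. Since $f^{s_{i-1}}(y)\in H_i(B)$ for every $i$, it satisfies the required inequalities. This proves the theorem. \qed

\section{Proof of Corollaries \ref{coro:hyp}--\ref{coro:ldp}}\label{sec:coro}

We use the following general fact, valid for every continuous map of a compact metric space \cite[Proposition 2.1]{PS05}. {\it Let $\mu$ be ergodic and $h^*<h(\mu)$. There is $\delta>0$ such that, for every neighborhood $\mathcal U$ of $\mu$ and all large $n$, there are at least $e^{nh^*}$ points $x$ with $\delta_{x,n}\in\mathcal U$ whose mutual $\bar d_n$-distances are at least $\delta$.} For $h^*\le0$ this only asks for one point, which the ergodic theorem provides.

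\begin{prop}\label{prop:count}
Let $\mu\in\M$ and $\eps>0$. For all large $n$ there are at least $e^{n(h(\mu)-\eps)}$ returns $H$ of order $n$ such that $\kappa(\delta_{H(z),n},\mu)\le\eps$ for all $z\in B$.
\end{prop}

\begin{proof}
Suppose first that $\mu$ is ergodic. Apply the fact above to $f:J\to J$, with $h^*=h(\mu)-\eps$ and with $\mathcal U$ the $\eps/2$-ball about $\mu$. To each of the resulting points assign a return by Proposition \ref{prop:return}. Once $2\eta_n<\min(\delta,\eps)$, these returns are all different and have the required property.

In general, entropy is the integral of the entropies of the ergodic components. So there are ergodic $\mu_1,\dots,\mu_k\in\M$ and weights $t_i>0$ with $\sum t_i=1$ such that
$$\kappa\Big(\mu,\sum t_i\mu_i\Big)<\eps/3,\qquad\sum t_ih(\mu_i)>h(\mu)-\eps/3.$$
Write $n=n_1+\dots+n_k$ with $n_i/n\to t_i$. Take all compositions $H_1\circ\dots\circ H_k$, where $H_i$ is one of the returns of order $n_i$ found above for $\mu_i$ and $\eps/3$. Different choices of the factors give different compositions. For large $n$ their number is at least $e^{n(h(\mu)-\eps)}$, and by the convexity of $\kappa$ they have the required property.
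\end{proof}

\begin{proof}[Proof of Corollary \ref{coro:hyp}]
Any non-empty family $\mathcal H$ of returns of the same order $N$ has a limit set $X_0\subset J$. On it $f^N$ is expanding and conjugate to the full shift on $\#\mathcal H$ symbols. The set $X(\mathcal H)=\bigcup_{j<N}f^j(X_0)$ is a transitive hyperbolic set of entropy at least $\frac1N\log\#\mathcal H$.

(i) Choose $N\ge n_0$ with $\eta_N\le\eps$, and let $\mathcal H$ consist of all returns of order $N$. Given $x\in J$, let $H_i$ be the return given by Proposition \ref{prop:return} for $f^{(i-1)N}(x)$. The point $y=\lim_k H_1\circ\dots\circ H_k(q)$ lies in $X(\mathcal H)$, and $\bar d_{kN}(x,y)\le\eps$ for all $k$.

(ii) Take the fixed points of the returns in Proposition \ref{prop:count}. They are different because the images of the returns are disjoint.

(iii) Let $\mathcal H$ be the family in Proposition \ref{prop:count} for one large order $N$. Every ergodic measure on $X(\mathcal H)$ is the limit of $\delta_{y,kN}$ as $k\to\infty$ for some $y\in X_0$. By convexity these measures are within $\eps$ of $\mu$, and hence so are all invariant measures on $X(\mathcal H)$. The function $\chi$ is upper semicontinuous on $\M$, because $\log|f'|$ is upper semicontinuous. So the last assertion follows by decreasing $\eps$.
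\end{proof}

Every $w\in J$ equals $f^\ell(z)$ for some $z\in B\cap J$. The points $H(z)$, with $H$ as in Proposition \ref{prop:count}, are different preimages of $w$ of order $n+\ell$. Therefore, for every $\mu\in\M$ and every neighborhood $\mathcal U$ of $\mu$,
\begin{equation}\label{eq:lower}
\liminf_{n\to\infty}\frac1n\log\ \min_{w\in J}\#\{y\in f^{-n}(w):\delta_{y,n}\in\mathcal U\}\ge h(\mu).
\end{equation}

\begin{proof}[Proof of Corollary \ref{coro:press}]
By (\ref{eq:lower}), the lower limit is at least $h(\mu)+\int\phi\,d\mu$ for every $\mu\in\M$, uniformly in $w$. So it is at least $P(\phi)$. The statement about hyperbolic sets follows in the same way from Corollary \ref{coro:hyp}(iii) and the variational principle.

The upper bound is known (compare \cite{Pr90}), and we include the argument. Fix $L\ge1$. No critical point in $J$ is periodic. So there is $r>0$ such that, for each critical point $c\in J$, no orbit visits $B(c,r)$ twice in $L$ consecutive steps. For all small $\eps$, the map $f$ is univalent on $B(z,\eps)$ whenever $z\in J$ lies outside these disks.

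Let $x\in J$. Count, with multiplicity, the points $y\in f^{-n}(w)$ such that $\dist(f^k(y),f^k(x))<\eps$ for all $k<n$. Going backward from $w$, there is at most one choice at each step, except at no more than $(2d-2)(n/L+1)$ steps, where there are at most $d$ choices. Let $E_n$ be a maximal $(n,\eps)$-separated subset of $J$, and let $\omega_\phi$ be the modulus of continuity of $\phi$. Then
$$\sum_{f^n(y)=w}e^{S_n\phi(y)}\le d^{(2d-2)(n/L+1)}\,e^{n\omega_\phi(\eps)}\sum_{x\in E_n}e^{S_n\phi(x)}.$$
The last sum does not depend on $w$ and grows at exponential rate at most $P(\phi)$. Now let $\eps\to0$ and then $L\to\infty$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{coro:ldp}]
Consider first the preimages of $w_n$. The lower bound follows from (\ref{eq:lower}). By Corollary \ref{coro:press}, for every continuous $\phi$,
$$\frac1n\log\int e^{n\int\phi\,d\nu}\,d\Sigma_n(\nu)\to P(\phi)-\log d.$$
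The space of probability measures on $J$ is compact. So the upper bound holds with the Legendre transform of $P-\log d$ as the rate function \cite[Theorem 4.5.3]{DZ}. Entropy is upper semicontinuous on $\M$ by Lyubich \cite{Ly}, and hence this transform equals $I$ \cite[Theorems 9.11 and 9.12]{Wa}.

Since the sequence $w_n$ is arbitrary, both bounds are uniform in the point $w\in J$. The measure of maximal entropy $\mu_f$ satisfies $f^*\mu_f=d\cdot\mu_f$ \cite{Ly}. So choosing $y$ according to $\mu_f$ is the same as choosing $w$ according to $\mu_f$ and then choosing $y$ uniformly in $f^{-n}(w)$. Integrating over $w$ gives both bounds in this case too.
\end{proof}

\end{document}
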